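\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Noncommutative $L^p$-spaces of type III]{Isomorphisms of noncommutative $L^p$-spaces and von Neumann algebras of type III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1\le p\ne2<\infty$, the $L^p$-space of a type III von Neumann algebra is never isomorphic as a Banach space to the $L^p$-space of a semifinite one. This answers a question left open by Haagerup, Rosenthal and Sukochev. If $p<2$, or if the type III algebra is hyperfinite, there is not even an isomorphic embedding. We first use changes of density to turn any Banach space embedding of $S^p(E)$ into $L^p(\N)$, with $E$ separable, into a complete embedding of $E$ into $S^p(L^p(\N\oplus\N^{\op}))$. We then exclude complete embeddings by modular theory. It also follows that, for properly infinite algebras with separable predual, the Banach space and the operator space classifications of $L^p$-spaces agree up to opposites.
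\end{abstract}

\maketitle

{\it Keywords: noncommutative $L^p$-spaces, isomorphic embeddings, change of density, type III factors.

2020 Mathematics subject classification: Primary 46L52, 46B03, 46L07.}

\section{Introduction}

The classification of $L^p$-spaces up to linear isomorphism goes back to Banach. For $1\le p\neq2<\infty$, there are two separable infinite-dimensional commutative examples, $\ell^p$ and $L^p(0,1)$. Haagerup, Rosenthal and Sukochev \cite{HRS} (2003) found exactly thirteen among the $L^p$-spaces of hyperfinite semifinite von Neumann algebras. They also showed that the hyperfinite factors $R_\lambda$ of type III$_\lambda$, $0<\lambda\le1$, all have isomorphic $L^p$-spaces. They left open whether this space is a new one: is $L^p(R_\lambda)$ isomorphic to the $L^p$-space of the hyperfinite II$_\infty$ factor? More generally, does the Banach space $L^p(\M)$ determine whether $\M$ is semifinite? We refer to \cite{PX} and \cite{HM2} for the background of this problem.

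More is known for operator spaces. Pisier \cite{P3} (2004) proved that $OH$ has no complete embedding into a semifinite $L^1$-space, whereas Junge \cite{J} (2006) embedded it into the predual of $R_1$. Xu \cite{X} (2006) obtained analogous results for $1<p<2$. Haagerup and Musat \cite{HM2} (2009) separated the preduals of semifinite and type III hyperfinite factors up to complete isomorphism, and found uncountably many classes in type III$_0$. These arguments depend on the matrix norms, which a Banach space isomorphism need not respect. To our knowledge, the Banach space question has remained open for every $p\ne2$.

The isometric theory suggests where matrix norms may be found; see \cite{Arh} for recent work in that setting. In the Arazy--Friedman description of the $1$-complemented subspaces of $S^p$ \cite{AF}, a full matrix space appears as $\{(w\otimes a_1,w^\top\otimes a_2)\}$. Boffy \cite{B} (2025) determined the positively $1$-complemented subspaces by means of one positive element of full support. Its polar decomposition normalizes the whole subspace, and multiplication by its powers moves the problem between $S^2$, $S^1$ and $S^p$. This change of density builds on Arhancet and Raynaud \cite{AR}.

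We use similar tools for maps that are neither positive nor contractive, and we solve the problem above (Theorem \ref{THM2}). A change of density moves each row and each column of an embedded copy of $S^p(E)$ to $L^2$, and the corresponding squares to $L^1$, where weak compactness is available. The polar decomposition of one element then normalizes all rows simultaneously. In the limit, the embedding takes the form
\[
w\otimes x\longmapsto\big(w\otimes a_1(x),\,w^\top\otimes a_2(x)\big),
\]
which is a complete embedding of $E$ (Theorem \ref{THM1}).

Several ideas are borrowed. Changes of density in isomorphic problems go back to Rosenthal and Maurey \cite{Mau}; see \cite{LP2,JP} for noncommutative versions. Subarrays and blocks of an embedded matrix basis were used by Arazy \cite{Ar} in Schatten spaces and in \cite{HRS} in finite algebras. In Section \ref{S6}, we cut a semifinite density by a spectral projection as Pisier does in \cite{P3}, and we use the fourth moment and truncation argument of \cite{HM1}.

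\subsection*{Structure of the paper}
\begin{itemize}
\item \textbf{Section \ref{S2}} fixes notation and lists the known results that we use.
\item \textbf{Section \ref{S3}} develops the changes of density. It ends with the construction of a completely bounded map from an array of bounded ones.
\item \textbf{Section \ref{S4}} states the two main theorems and derives their consequences for classification.
\item \textbf{Section \ref{S5}} proves Theorem \ref{THM1}.
\item \textbf{Sections \ref{S6} and \ref{S7}} prove Theorem \ref{THM2}, for $p<2$ and for $p>2$ respectively.
\end{itemize}

\section{Noncommutative $L^p$-spaces and background}\label{S2}

We use Haagerup's spaces $L^p(\N)$, with the trace functional $\tr$ on $L^1(\N)$; see \cite{PX}, and \cite{T} for von Neumann algebras. When $\N$ is semifinite, they may be identified with the tracial spaces $L^p(\N,\tau)$, compatibly with products. A \emph{density} is a positive $d\in L^1(\N)$ with $\tr d=1$. It is \emph{faithful} if its support is $1$. We write $B_r$ for the closed unit ball of $L^r$, $p'$ for the conjugate exponent, and $\eps_i,\eps'_j$ for independent random signs. An algebra is \emph{hyperfinite} if it is generated by an increasing sequence of finite-dimensional unital subalgebras.

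For a closed subspace $E\subset L^p(\M)$, let $S^p_n(E)\subset L^p(M_n\otimes\M)$ be the space of $n\times n$ matrices over $E$. Let $S^p(E)$ be the closure of the finite matrices over $E$ in $L^p(B(\ell^2)\overline\otimes\M)$. The norm $\|a\|_{cb}$ of a map between two such subspaces is the supremum of the norms of $\Id\otimes a$ on $S^p_n(E)$ (see \cite{P2}). We call $a$ a \emph{complete embedding} if these maps are bounded above and below, uniformly in $n$.

There is a linear isometry $x\mapsto x^\circ$ from $L^p(\N)$ onto $L^p(\N^{\op})$ that reverses products. It satisfies $\|\sum e_{ij}\otimes x_{ij}^\circ\|_p=\|\sum e_{ji}\otimes x_{ij}\|_p$. We set
\[
\tN:=B(\ell^2)\overline\otimes(\N\oplus\N^{\op}).
\]
This algebra is properly infinite, and it is semifinite if $\N$ is.

Besides H\"older's inequality, we use the following standard facts.
\begin{enumerate}
\item[(P1)] If a bounded net $(b_i)$ tends to $0$ $*$-strongly and $x\in L^r(\N)$, $r<\infty$, then $b_ix\to0$ and $xb_i\to0$.
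\item[(P2)] If $x,y\in L^r(\N)$ and $xx^*\le yy^*$, then $x=yv$ for a contraction $v\in\N$. For $0<\theta\le1$, the map $x\mapsto x^\theta$ is monotone and concave on positive elements, and $ex^\theta e\le(exe)^\theta$ for every projection $e$.
\item[(P3)] For $x,y\in L^1(\N)_+$ and $0<\theta\le1$, $\|x^\theta-y^\theta\|_{1/\theta}\le\|x-y\|_1^\theta$ \cite{Ko}. The square root is continuous from $L^{p/2}(\N)_+$ to $L^p(\N)_+$ \cite{Ray}.
\item[(P4)] For $1\le p\le2$, $\E\|\sum\eps_ix_i\|_p\le(\sum\|x_i\|_p^p)^{1/p}$. For $1<q<\infty$, $L^q(\N)$ is uniformly convex, with a modulus independent of $\N$.
\item[(P5)] For a faithful density $D$, $Y\in\N$ and $0\le\theta\le1$, the three lines lemma gives $\|D^{\theta/2}YD^{(1-\theta)/2}\|_2\le\max(\|D^{1/2}Y\|_2,\|YD^{1/2}\|_2)$.
\end{enumerate}

\begin{theorem}[Khintchine inequality \cite{LP1,JX}]\label{Kh}
Let $2\le p<\infty$. For $x_i\in L^p(\N)$, put $m=\max(\|\sum x_ix_i^*\|_{p/2},\|\sum x_i^*x_i\|_{p/2})^{1/2}$. Then $m\le(\E\|\sum\eps_ix_i\|_p^p)^{1/p}\le K_p\,m$.
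\end{theorem}

\begin{theorem}[Subsequence splitting \cite{Ran,RX}]\label{split}
Every bounded sequence in $L^1(\N)$ has a subsequence of the form $y_j+w_j$, where $(y_j)$ converges weakly and $w_j=Q_jw_jQ_j$ for pairwise orthogonal projections $Q_j$.
\end{theorem}

Finally, let $\varphi$ be a faithful normal state and let $(y_j)$ converge weakly in $L^1(\N)$. Akemann's criterion \cite{Ak} gives
\begin{equation}\label{Ak}
\sup_j|\tr(y_jb)|\longrightarrow0\qquad\text{as }\varphi(b)\to0,\quad0\le b\le1.
\end{equation}

\section{Results on changes of density}\label{S3}

Whenever $1\le p<2$, we put
\[
s:=\frac1p-\frac12\in\Big(0,\frac12\Big].
\]
Multiplication by $d^s$, for a density $d$, is then a contraction from $L^2$ to $L^p$. The first lemma is known in substance \cite{Mau,LP2,H}. We include a proof of the form that we need.

\begin{lemma}\label{dens}
Let $1\le p<2$ and $\mathcal R\subset L^p(\N)$.
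\begin{enumerate}
\item If every convex combination of the elements $zz^*$, $z\in\mathcal R$, lies in $B_{p/2}$, then $\mathcal R\subset d^sB_2$ for some density $d$.
\item If $\mathcal R$ is the image of the unit ball under a contraction $u:\ell^2\to L^p(\N)$, then $\mathcal R\subset K(d^sB_2+B_2d^s)$ for some density $d$, where $K$ depends only on $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in L^{p'}(\N)$, let $\nu(y)=\sup_{z\in\mathcal R}|\tr(yz)|$. Put $G(y)=y^*y$ in case (1), and $G(y)=K^2(y^*y+yy^*)$ in case (2). For finite families,
\[
\sum\nu(y_i)^2\le\Big\|\sum G(y_i)\Big\|_{p'/2}.
\]
In case (1), this is H\"older's inequality for a row and a column. In case (2), the left side equals $\E\|u^*(\sum\eps_iy_i)\|^2$. We apply Theorem \ref{Kh} if $p>1$. If $p=1$, we use the little Grothendieck inequality $\sum\|u^*y_i\|^2\le\|\sum y_i^*y_i\|+\|\sum y_iy_i^*\|$ of \cite{H}.

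The usual Hahn--Banach argument now gives a positive functional $\psi$ of norm at most one on $L^{p'/2}(\N)$ such that $\nu(y)^2\le\psi(G(y))$. If $p=1$, we may replace $\psi$ by its normal part. Indeed, the singular part vanishes on a net of projections $e_\alpha\uparrow1$; apply the inequality to $e_\alpha ye_\alpha$ and use that $\nu$ is weak* lower semicontinuous. Since $(p'/2)'=1/(2s)$, there is in all cases a density $d$ with $\psi\le\tr(d^{2s}\,\cdot)$.

Thus, for $z\in\mathcal R$, the number $|\tr(yz)|^2$ is at most $\|yd^s\|_2^2$ in case (1), and at most $K^2(\|yd^s\|_2^2+\|d^sy\|_2^2)$ in case (2). We conclude by the Riesz representation theorem in $L^2$ or in $L^2\oplus L^2$.
\end{proof}

Away from a disjoint sequence of projections, a sequence of densities can be replaced by a single one of full support.

\begin{lemma}\label{tight}
Let $1\le p<2$, let $h$ be a faithful density, and let $(d_j)$ be densities. After passing to a subsequence, there are pairwise orthogonal projections $Q_j$ with the following property. For each $\eps>0$, there is $R$ such that
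\[
Q_j^\perp d_j^s\in R\,h^sB_\infty+\eps B_{1/s}\qquad\text{for all large }j.
\]
\end{lemma}

\begin{proof}
Write $d_j=y_j+w_j$ as in Theorem \ref{split}. Let $\varphi=\tr(h\,\cdot)$ and $\delta_j=Q_j^\perp d_jQ_j^\perp=Q_j^\perp y_jQ_j^\perp$. For $L>0$, let $r_j=(\delta_j-Lh)_+$, with support $f_j$. Then $L\varphi(f_j)\le\tr(\delta_jf_j)\le1$. The positive contraction $b_j=Q_j^\perp f_jQ_j^\perp$ therefore satisfies
\[
\varphi(b_j)^{1/2}\le L^{-1/2}+\varphi(Q_j)^{1/2},\qquad\tr r_j\le\tr(y_jb_j).
\]
By \eqref{Ak}, we can fix $L$ so that $\|r_j\|_1^s\le\eps$ for all large $j$. By (P2),
\[
Q_j^\perp d_j^{2s}Q_j^\perp\le\delta_j^{2s}\le(Lh+r_j)^{2s},
\]
so $Q_j^\perp d_j^s=(Lh+r_j)^sv_j$ with $\|v_j\|\le1$. By (P3), $(Lh+r_j)^s$ is within $\eps$ of $L^sh^s$.
\end{proof}

A \emph{block sequence} is a sequence $(\lambda^k)$ of nonnegative unit vectors of $\ell^2$, with successive finite supports, such that $\|\lambda^k\|_\infty\to0$. A sequence $(z_j)$ in $L^p$ is \emph{dominated} if $\|\sum\lambda_jz_j\|_p\le C\|\lambda\|_2$ for some $C$ and all finitely supported $\lambda$.

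\begin{lemma}\label{polar}
Let $1\le p\ne2<\infty$, let $\A$ be properly infinite, and let $(Q_j)$ be pairwise orthogonal projections in $\A$. Consider countably many dominated sequences $z=(z_j)$ with $z_j\in L^p(\A)Q_j$. There are a block sequence $(\lambda^k)$ and partial isometries $U_k\in\A$, with $U_k^*U_k\le\sum_{j\in\operatorname{supp}\lambda^k}Q_j$, such that the following holds for each of these sequences. With $z^k=\sum_j\lambda^k_jz_j$, the limit $\widehat z=\lim_kz^kU_k^*$ exists, and $\|z^k-\widehat zU_k\|_p\to0$.
\end{lemma}

\begin{proof}
Enumerate the sequences as $z^{(l)}$. Choose isometries $W_l\in\A$ with orthogonal ranges, and $c_l>0$ so small that $z_j=\sum_lc_lW_lz^{(l)}_j$ is dominated. Since $z_j^{(l)}=c_l^{-1}W_l^*z_j$, it suffices to treat this one sequence.

For $i\ne j$ we have $z_iz_j^*=0$, so $z^k(z^k)^*=\sum_j(\lambda^k_j)^2z_jz_j^*$. We choose the blocks so that these convex combinations converge in $L^{p/2}(\A)$.

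If $p>2$, this space is reflexive, and we apply Mazur's lemma to a weakly convergent subsequence of $(z_jz_j^*)$. Averaging more and more consecutive convex blocks ensures that $\|\lambda^k\|_\infty\to0$.

If $p<2$, Lemma \ref{dens}(1) gives $z_jz_j^*=d^sg_jd^s$ with $(g_j)$ bounded in $L^1(\A)$. Along a subsequence, write $g_j=y_j+w_j$ as in Theorem \ref{split}. By (P1), $\|d^sw_jd^s\|_{p/2}\to0$, so we may assume that $\sum_j\|d^sw_jd^s\|_{p/2}^{p/2}<\infty$. As $\|\cdot\|_{p/2}^{p/2}$ is subadditive, successive convex combinations of these terms tend to $0$. It remains to apply Mazur's lemma to $(y_j)$ in $L^1(\A)$, as before.

By (P3), $|(z^k)^*|$ converges to some $\widehat z\in L^p(\A)$. Take $U_k$ from the polar decomposition $z^k=|(z^k)^*|U_k$.
\end{proof}

We need some notation for placing a matrix in blocks. Let $(\mu^m)$ and $(\lambda^k)$ be block sequences, and let $\mathbf m=(m_1<\dots<m_n)$, $\mathbf k=(k_1<\dots<k_n)$. For $y\in S^p_n(E)$, set
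\[
y^{\mathbf{mk}}:=\sum_{\alpha,\beta=1}^n\sum_{i,j}\mu_i^{m_\alpha}\lambda_j^{k_\beta}\,e_{ij}\otimes y_{\alpha\beta}.
\]
The blocks are orthonormal, so $\|y^{\mathbf{mk}}\|=\|y\|$. In a limit over increasing tuples, the first coordinate tends to infinity.

\begin{proposition}\label{array}
Let $1\le p\ne2<\infty$, let $E\subset L^p(\M)$ be separable, and let $\A$ be properly infinite. Let $(P_i)$ and $(Q_j)$ be two sequences of pairwise orthogonal projections in $\A$. Let $X_{ij}:E\to P_iL^p(\A)Q_j$ be linear maps such that $X(y):=\sum X_{ij}(y_{ij})$ satisfies $\|X(y)\|\le C\|y\|$ for all finite matrices $y$.

Then there are block sequences $(\mu^m)$, $(\lambda^k)$, partial isometries $V_m,U_k$ with
\begin{equation}\label{supp}
V_mV_m^*\le\sum_{i\in\operatorname{supp}\mu^m}P_i,\qquad U_k^*U_k\le\sum_{j\in\operatorname{supp}\lambda^k}Q_j,
\end{equation}
and a map $a:E\to L^p(\A)$ with $\|a\|_{cb}\le C$, such that $X^{mk}:=\sum_{i,j}\mu^m_i\lambda^k_jX_{ij}$ satisfies
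\begin{equation}\label{approx}
\lim_m\limsup_k\|X^{mk}(x)-V_ma(x)U_k\|=0,\qquad x\in E.
\end{equation}
Moreover, for $y\in S^p_n(E)$,
\begin{equation}\label{low}
\limsup_{\mathbf m}\limsup_{\mathbf k}\|X(y^{\mathbf{mk}})\|\le\|(\Id\otimes a)y\|.
\end{equation}
\end{proposition}

\begin{proof}
The sequences $(X_{ij}(x))_j$ are dominated with constant $C\|x\|$. Apply Lemma \ref{polar} to them, for all $i$ and all $x$ in a countable dense set. By uniform boundedness, its conclusion holds for all $x\in E$. We obtain linear maps
\[
A_i(x)=\lim_k\sum_j\lambda^k_jX_{ij}(x)U_k^*\in P_iL^p(\A),
\]
and $(A_i(x))_i$ is again dominated with constant $C\|x\|$. Applying the lemma in the same way to the adjoints $(A_i(x)^*)_i$ gives $\mu^m$, $V_m$ and
\[
a(x)=\lim_mV_m^*\sum_i\mu^m_iA_i(x)=\lim_m\lim_kV_m^*X^{mk}(x)U_k^*.
\]
The two approximations provided by the lemma yield \eqref{approx}.

By \eqref{supp}, the row $V=(V_{m_\alpha})_\alpha$ and the column $U=(U_{k_\beta})_\beta$ are contractions. The matrix $V^*X(y^{\mathbf{mk}})U^*$ has norm at most $C\|y\|$, and its entries are $V_{m_\alpha}^*X^{m_\alpha k_\beta}(y_{\alpha\beta})U_{k_\beta}^*$. Taking limits gives $\|a\|_{cb}\le C$. By \eqref{approx}, $X(y^{\mathbf{mk}})-V((\Id\otimes a)y)U$ tends to $0$ in the iterated limit, which gives \eqref{low}.
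\end{proof}

\section{Description of isomorphic embeddings between noncommutative $L^p$-spaces}\label{S4}

The first main result recovers the matrix norms from the Banach space structure.

\begin{theorem}\label{THM1}
Let $1\le p\ne2<\infty$, let $\M,\N$ be von Neumann algebras, and let $E\subset L^p(\M)$ be a separable closed subspace.
\begin{enumerate}
\item If $S^p(E)$ is isomorphic as a Banach space to a subspace of $L^p(\N)$, then there is a complete embedding of $E$ into $L^p(\tN)$.
\item If $E=L^p(\M)$ and $S^p(E)$ is isomorphic to a complemented subspace of $L^p(\N)$, then there are completely bounded maps $a:E\to L^p(\tN)$ and $b:L^p(\tN)\to E$ with $ba=\Id_E$.
\end{enumerate}
\end{theorem}

The second one answers the question of the introduction.

\begin{theorem}\label{THM2}
Let $1\le p\ne2<\infty$, let $\N$ be semifinite, and suppose that $L^p(\M)$ is isomorphic as a Banach space to a subspace of $L^p(\N)$. Then $\M$ is semifinite in each of the following cases:
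\begin{enumerate}
\item $p<2$;
\item the subspace is complemented;
\item $\M$ is hyperfinite.
\end{enumerate}
In particular, semifiniteness of an arbitrary von Neumann algebra $\M$ is an isomorphic invariant of the Banach space $L^p(\M)$.
\end{theorem}

We do not decide the remaining case, that of uncomplemented embeddings with $p>2$ and $\M$ not hyperfinite. Before turning to the proofs, we record two consequences of Theorem \ref{THM1}.

\begin{corollary}\label{class}
Let $1\le p\ne2<\infty$, and let $\M,\N$ be properly infinite with separable preduals. Then $L^p(\M)$ and $L^p(\N)$ are isomorphic if and only if $L^p(\M\oplus\M^{\op})$ and $L^p(\N\oplus\N^{\op})$ are completely isomorphic. If $\M\simeq\M^{\op}$ and $\N\simeq\N^{\op}$, this holds if and only if $L^p(\M)$ and $L^p(\N)$ are completely isomorphic.
\end{corollary}

\begin{proof}
If $F$ is the $L^p$-space of a properly infinite algebra, then $F\simeq S^p(F)$ contains $\ell^p(F)$ as a completely complemented subspace. Hence $F$ is completely isomorphic to $F\oplus F$. As $L^p(\M^{\op})$ is isometric to $L^p(\M)$, this proves the ``if'' part and the last assertion.

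Suppose that $L^p(\M)$ and $L^p(\N)$ are isomorphic. Put $F=L^p(\M\oplus\M^{\op})$ and $F'=L^p(\N\oplus\N^{\op})\simeq L^p(\tN)$. By Theorem \ref{THM1}(2), $F'$ contains a completely complemented copy of $L^p(\M)$. Passing to opposites, it also contains one of $L^p(\M^{\op})$. So $F'\simeq F'\oplus F'$ contains one of $F$. The roles of $F$ and $F'$ are symmetric, and Pe\l czy\'nski's decomposition method concludes.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item There is a continuum of hyperfinite factors of type III$_0$ whose preduals are pairwise nonisomorphic Banach spaces.
\item Let $\M$ be properly infinite with separable predual. If $\M_*$ is isomorphic to a complemented subspace of the predual of an injective algebra, then $\M$ is injective.
\end{enumerate}
\end{corollary}

\begin{proof}
In \cite{HM2}, a continuum of such factors is constructed with preduals that are pairwise not completely isomorphic. By the classification of injective factors \cite{T}, each is isomorphic to its opposite. So (1) follows from Corollary \ref{class}.

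For (2), Theorem \ref{THM1}(2) and duality factor $\Id_\M$ through an injective algebra by completely bounded maps. Extending the first map to $B(H)\supset\M$ gives a completely bounded projection from $B(H)$ onto $\M$. Such a projection forces $\M$ to be injective \cite{CS,P1}.
\end{proof}

\section{Proof of Theorem \ref{THM1}}\label{S5}

Let $T:S^p(E)\to L^p(\N)$ satisfy $\|y\|\le\|Ty\|\le C\|y\|$, and put $T_{ij}(x)=T(e_{ij}\otimes x)$. The range of $T$ is separable, so it is supported by a $\sigma$-finite corner of $\N$. We may therefore assume that $\N$ has a faithful density $h$. We may also pass to subsequences of rows and of columns, since this restricts $T$ to a contractively complemented copy of $S^p(E)$.

\subsection{The case $p<2$.}\label{S51}
Let $\K=h^sB_2+B_2h^s$. Orthogonality in $L^2$ gives
\begin{equation}\label{sqrt}
\E\Big\|\sum_{l=1}^r\eps_lz_l\Big\|_p\le2\sqrt r,\qquad z_1,\dots,z_r\in\K.
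\end{equation}
Call an array $(z_{ij})$ in $L^p(\N)$ \emph{negligible} if
\[
\lim_{R\to\infty}\limsup_i\limsup_j\operatorname{dist}(z_{ij},R\K)=0.
\]
Negligible arrays form a vector space. Fix a sequence $(x_l)_{l\ge1}$ whose linear span $E_0$ is dense in $E$.

\begin{lemma}\label{negl}
After passing to subsequences of rows and of columns, there are two sequences $(P_i)$, $(Q_j)$ of pairwise orthogonal projections such that, with
\[
T^0_{ij}(x):=P_iT_{ij}(x)Q_j+Q_jT_{ij}(x)P_i,
\]
the array $(T_{ij}(x)-T^0_{ij}(x))$ is negligible for every $x\in E_0$.
\end{lemma}

\begin{proof}
Lemma \ref{dens}(2), applied to $\lambda\mapsto\sum_i\lambda_iT_{ij}(x_l)$, gives a density $d_{j,l}$. Put $d_j=\sum_l2^{-l}d_{j,l}$. Define densities $c_i$ from the rows in the same way. By (P2), for each $x\in E_0$ there is $L$ such that, for all $i,j$,
\begin{equation}\label{two}
T_{ij}(x)\in L(d_j^sB_2+B_2d_j^s)\quad\text{and}\quad T_{ij}(x)\in L(c_i^sB_2+B_2c_i^s).
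\end{equation}
Apply Lemma \ref{tight} to $(d_j)$ and to $(c_i)$, obtaining $(Q_j)$ and $(P_i)$. With $z=T_{ij}(x)$, we have
\[
z-T^0_{ij}(x)=Q_j^\perp zQ_j^\perp+P_i^\perp zQ_j+Q_jzP_i^\perp-Q_jzQ_j.
\]
The first term is negligible, by the first inclusion in \eqref{two} and Lemma \ref{tight}. For the others, write $z=c_i^s\xi+\eta c_i^s$ with $\|\xi\|_2,\|\eta\|_2\le L$. For fixed $i$, $\|c_i^sQ_j\|_{1/s}\to0$ as $j\to\infty$. Hence
\[
P_i^\perp zQ_j=P_i^\perp c_i^s\xi Q_j+o(1),\qquad Q_jzP_i^\perp=Q_j\eta c_i^sP_i^\perp+o(1),
\]
and $Q_jzQ_j=o(1)$. By Lemma \ref{tight}, these three arrays are negligible too.
\end{proof}

Regard $\N\oplus\N^{\op}$ as a corner of $\tN$, and set
\[
X_{ij}(x)=\big(P_iT_{ij}(x)Q_j,\ (Q_jT_{ij}(x)P_i)^\circ\big).
\]
This element lies in $\widetilde P_iL^p(\tN)\widetilde Q_j$, where $\widetilde P_i=(P_i,P_i^\circ)$ and $\widetilde Q_j=(Q_j,Q_j^\circ)$. For a finite matrix $y$,
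\[
\sum_{i,j}P_iT_{ij}(y_{ij})Q_j=\E\Big[\Big(\sum\eps_iP_i\Big)\,T\big((\eps_i\eps'_jy_{ij})\big)\Big(\sum\eps'_jQ_j\Big)\Big],
\]
and there is a similar formula for the second component. So $\|X(y)\|\le2C\|y\|$, and Proposition \ref{array} gives a completely bounded map $a$. We must bound it below.

Let $y$ be an $n\times n$ matrix over $E_0$. For increasing $n$-tuples $I,J$, let $y_{IJ}$ be the copy of $y$ in the rows $I$ and the columns $J$. Put $T^0(y)=\sum T^0_{ij}(y_{ij})$, so that $\|T^0(y)\|\le2\|X(y)\|$. We claim that
\begin{equation}\label{liminf}
\liminf_I\liminf_J\|T^0(y_{IJ})\|\ge\|y\|.
\end{equation}
Let $\gamma$ exceed the left side, and let $\eps>0$. By Lemma \ref{negl}, there are $R$ and copies $y_1,y_2,\dots$ of $y$, in pairwise disjoint rows and columns, such that $\|T^0(y_l)\|<\gamma$ and $\operatorname{dist}(Ty_l-T^0(y_l),R\K)<\eps$. By (P4) and \eqref{sqrt},
\[
r^{1/p}\|y\|\le\E\Big\|\sum_{l=1}^r\eps_lTy_l\Big\|\le(\gamma+\eps)r^{1/p}+2R\sqrt r.
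\]
Since $p<2$, letting $r\to\infty$ proves the claim.

Given $\mathbf m,\mathbf k$, choose $I,J$ at random, with independent coordinates, so that $i_\alpha$ has law $((\mu_i^{m_\alpha})^2)_i$ and $j_\beta$ has law $((\lambda_j^{k_\beta})^2)_j$. Put
\[
W=X(y^{\mathbf{mk}}),\qquad W_J=\sum_{\alpha,\beta,i}\mu_i^{m_\alpha}X_{ij_\beta}(y_{\alpha\beta}).
\]
Orthogonality of the $\widetilde Q_j$ gives $WW^*=\E_JW_JW_J^*$. Orthogonality of the $\widetilde P_i$ gives $W_J^*W_J=\E_I|X(y_{IJ})|^2$. The function $G\mapsto\tr G^{p/2}$ is concave, so
\[
\|X(y^{\mathbf{mk}})\|^p\ge\E\|X(y_{IJ})\|^p.
\]
For fixed $\mathbf m$, only finitely many $I$ occur. Hence \eqref{liminf} and \eqref{low} give $\|(\Id\otimes a)y\|\ge\|y\|/2$. By density of $E_0$, the map $a$ is a complete embedding.

\subsection{The case $p>2$.}
Here we take $X_{ij}(x)=e_{ij}\otimes(T_{ij}(x),T_{ij}(x)^\circ)$, with the projections $e_{ii}\otimes1$ and $e_{jj}\otimes1$. Applying Theorem \ref{Kh} twice, as in \cite{HP}, shows that $(\E\|\sum\eps_i\eps'_jz_{ij}\|_p^p)^{1/p}$ lies between the largest of
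\[
\Big\|\sum e_{ij}\otimes z_{ij}\Big\|_p,\ \ \Big\|\sum e_{ji}\otimes z_{ij}\Big\|_p,\ \ \Big\|\sum z_{ij}z_{ij}^*\Big\|_{p/2}^{1/2},\ \ \Big\|\sum z_{ij}^*z_{ij}\Big\|_{p/2}^{1/2}
\]
and $K$ times this number, where $K$ depends only on $p$. Consequently $\|X(y)\|\le2C\|y\|$, and Proposition \ref{array} provides a map $a$. With $G_{ij}(x)=|T_{ij}(x)|^2+|T_{ij}(x)^*|^2$, we also get
\begin{equation}\label{chaos}
\|y\|\le K\|X(y)\|+K\Big\|\sum G_{ij}(y_{ij})\Big\|_{p/2}^{1/2}.
\end{equation}

If $r$ positions $(i_l,j_l)$ lie in distinct rows and columns, Theorem \ref{Kh} gives $\|\sum_lG_{i_lj_l}(x)\|_{p/2}\le2C^2r^{2/p}\|x\|^2$. Draw $r$ independent positions with law $(\mu_i^m\lambda_j^k)^2$. Two of them share a row or a column with probability at most $r^2(\|\mu^m\|_\infty^2+\|\lambda^k\|_\infty^2)$. Taking the expectation of $\frac1r\sum_lG_{i_lj_l}(x)$, we obtain
\[
\Big\|\sum_{i,j}(\mu_i^m\lambda_j^k)^2G_{ij}(x)\Big\|_{p/2}\le2C^2\|x\|^2\big(r^{2/p-1}+r^2\|\mu^m\|_\infty^2+r^2\|\lambda^k\|_\infty^2\big).
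\]
As $r$ is arbitrary and $p>2$, the left side tends to $0$ when $m,k\to\infty$. So the last term of \eqref{chaos}, applied to $y^{\mathbf{mk}}$, vanishes in the limit. Then \eqref{low} gives $\|y\|\le K\|(\Id\otimes a)y\|$. This completes the proof of (1).

\subsection{The complemented case.}
Statement (2) is invariant under duality, so we assume $p<2$ and keep the objects of Subsection \ref{S51}. Let $S:L^p(\N)\to S^p(E)$ be a bounded left inverse of $T$, with entries $S_{ij}$.

Let $(i_l,j_l)$ be $r$ positions in distinct rows and columns, and let $z_l\in\K$. The projection of $S^p(E)$ onto these positions is contractive. Averaging over signs and using \eqref{sqrt}, we get
\[
\Big(\sum_{l=1}^r\|S_{i_lj_l}z_l\|^p\Big)^{1/p}\le2\|S\|\sqrt r.
\]
Hence $\sup_{z\in\K}\|S_{ij}z\|\to0$ as $\min(i,j)\to\infty$. Since $S_{ij}T_{ij}=\Id_E$, Lemma \ref{negl} gives
\begin{equation}\label{inv}
\lim_i\limsup_j\|x-S_{ij}T^0_{ij}(x)\|=0,\qquad x\in E_0.
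\end{equation}

For $w\in L^p(\tN)$, write $\widetilde P_iw\widetilde Q_j=(w_1,w_2^\circ)$ and put $F_{ij}(w)=S_{ij}(w_1+w_2)$. Averaging over signs on rows and columns, as in Subsection \ref{S51}, shows that every finite corner of the matrix $(F_{ij}(w))$ has norm at most $2\|S\|\|w\|$. Let $F^{mk}=\sum\mu_i^m\lambda_j^kF_{ij}$. Along a free ultrafilter, define the weak* limit
\[
b(w)=\lim_m\lim_kF^{mk}(V_mwU_k)\in E^{**}.
\]

For $w\in S^p_n(L^p(\tN))$, the element $W=\sum V_{m_\alpha}w_{\alpha\beta}U_{k_\beta}$ has norm at most $\|w\|$. By \eqref{supp}, $F^{m_\alpha k_\beta}(W)=F^{m_\alpha k_\beta}(V_{m_\alpha}w_{\alpha\beta}U_{k_\beta})$. The matrix with these entries is a compression of $(F_{ij}(W))$, so its norm is at most $2\|S\|\|w\|$. We take the limits in $k_n,\dots,k_1$ and then in $m_n,\dots,m_1$. This shows that $(\Id\otimes b)w$ has norm at most $2\|S\|\|w\|$ in $S^p_n(E)^{**}$.

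Next, $F^{mk}X^{mk}(x)=\sum(\mu_i^m\lambda_j^k)^2S_{ij}T^0_{ij}(x)$. Thus \eqref{approx} and \eqref{inv} give $ba(x)=x$ on $E_0$, and hence on $E$. If $p>1$, then $E^{**}=E$ and we are done. If $p=1$, compose $b$ with the projection of $\M^*$ onto $\M_*$. Applied entrywise, it is the contractive projection of $(M_n\otimes\M)^*$ onto its normal part. \qed

\section{Proof of Theorem \ref{THM2}, for $p<2$}\label{S6}

Suppose that $\M$ is not semifinite. Passing to a corner, we assume that it is $\sigma$-finite and of type III. Then $\M\simeq B(\ell^2)\overline\otimes\M$. By Theorem \ref{THM1}(1), every separable subspace of $L^p(\M)$ embeds completely into a semifinite $L^p$-space. This reduction is valid for all $p\ne2$.

Fix a faithful density $h$ of $\M$. Let $\varphi=\tr(h\,\cdot)$, and let $\sigma$ be its modular group.

\subsection{Construction of test matrices.}
The next lemma is the only place, apart from proper infiniteness, where the type III assumption is used.

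\begin{lemma}\label{III}
For every $t_0>1$, there are $u_1,\dots,u_n\in\M$ and $t_1,\dots,t_n\ge t_0$ such that
\[
\sum t_lu_l^*u_l\le1,\qquad\sum t_l^{-1}u_lu_l^*\le1,\qquad\sum\tr(u_l^*h^{1/2}u_lh^{1/2})\ge\frac13.
\]
\end{lemma}

\begin{proof}
Fix $0<\eps<1$. Call a pair $(x,t)\in\M\times[t_0,\infty)$ admissible if
\[
\|xh^{1/2}-t^{-1}h^{1/2}x\|_2\le\eps\|xh^{1/2}\|_2.
\]
Let $e\neq0$ be a $\sigma$-invariant projection. It is properly infinite, so there are $w_l\in e\M e$ with $w_lw_l^*=e$ and $\varphi(w_l^*w_l)\to0$. Thus the operator $xh^{1/2}\mapsto h^{1/2}x$, $x\in e\M e$, is unbounded. Its closure is the square root of the modular operator of $e\M e$, so it has a spectral value $t\ge t_0$. An approximate eigenvector gives an admissible pair $(x,t)$ with $0\ne x\in e\M e$.

Let $\mathcal C$ be the set of finite sums $G=\sum(t_lx_l^*x_l+t_l^{-1}x_lx_l^*)$ over admissible pairs. It is a $\sigma$-invariant convex cone. We claim that $1$ lies in its weak* closure. Otherwise, some normal hermitian functional $\psi$ satisfies $\psi(1)>0$ and $\psi\le0$ on $\mathcal C$. The time averages of $\psi$ under $\sigma$ converge in norm, by the mean ergodic theorem in $L^2(\M)$ and the density of $h^{1/2}L^2(\M)$ in $L^1(\M)$. So we may assume that $\psi$ is invariant. The support $e$ of its positive part is then nonzero and invariant, and $\psi$ is positive and faithful on $e\M e$. This contradicts the previous paragraph.

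By convexity, there is $G\in\mathcal C$ with $\|(G-1)h^{1/2}\|_2\le\eps$. Put $g=\min(1,G^{-1/2})$ and $u_l=gx_lg$. The first two inequalities follow from $g\le1$ and $gGg\le1$.

For the third, consider $\xi=(t_l^{1/2}x_lh^{1/2})_l$ and $\eta=(t_l^{-1/2}h^{1/2}x_l)_l$ in $\ell^2_n(L^2(\M))$. Define $\xi',\eta'$ in the same way from the $u_l$. We have
\[
\|\xi\|^2+\|\eta\|^2=\varphi(G)=1+O(\eps),\qquad\|\xi-\eta\|\le\eps\|\xi\|.
\]
Each of $1-g$, $(1-g)G^{1/2}$ and $|G^{1/2}-1|$ is a function of $G$ bounded by $|G-1|$. Hence
\[
\|\xi'-g\xi\|\le\|G^{1/2}(1-g)h^{1/2}\|_2\le\eps,
\]
\[
\|(1-g)\eta\|\le\|(1-g)h^{1/2}G^{1/2}\|_2\le2\eps.
\]
In the same way, $\|\eta'-\eta g\|\le\eps$ and $\|\xi(1-g)\|\le2\eps$. So $\xi'$ and $\eta'$ are both within $O(\eps)$ of $\xi$, and $\|\xi\|^2=\frac12+O(\eps)$, with absolute constants. The third sum in the statement equals $\langle\xi',\eta'\rangle$, so it suffices to take $\eps$ small.
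\end{proof}

We now tensor the $u_l$ with matrices of the opposite modular frequency. In $M_2^{\otimes n}$, let $\rho=\bigotimes_l(1+t_l^2)^{-1}\operatorname{diag}(1,t_l^2)$. Let $\gamma_l$ be $(t_l+t_l^{-1})^{1/2}e_{12}$, placed in the $l$-th factor. Then
\begin{equation}\label{gamma}
\rho^\theta\gamma_l=t_l^{-2\theta}\gamma_l\rho^\theta,\qquad\Tr(\rho\gamma_i^*\gamma_j)=\delta_{ij}t_i,\qquad\Tr(\rho\gamma_i\gamma_j^*)=\delta_{ij}t_i^{-1}.
\end{equation}
Put $Y=\sum_l\gamma_l\otimes u_l$ and $D=\rho\otimes h$.

\begin{lemma}\label{test}
We have $\|D^{\theta/2}YD^{(1-\theta)/2}\|_2\le1$ for $0\le\theta\le1$. Moreover, there is $Y_0\in M_2^{\otimes n}\otimes\M$ with $\|Y_0\|\le9$ and $|\tr(Y_0^*D^{1/2}YD^{1/2})|\ge1/6$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{gamma} and Lemma \ref{III} for $\theta=0,1$, and from (P5) in general. Likewise $\tr(Y^*D^{1/2}YD^{1/2})\ge1/3$. A direct computation gives
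\[
\Tr(\rho\gamma_i^*\gamma_j\gamma_k^*\gamma_l)=\delta_{ij}\delta_{kl}\,t_it_k+\delta_{il}\delta_{jk}\,t_it_j^{-1};
\]
when the four indices agree, both sides equal $t_i^2+1$. Therefore
\[
\tr(D|Y|^4)=\varphi\Big(\Big(\sum_it_iu_i^*u_i\Big)^2+\sum_it_iu_i^*\Big(\sum_jt_j^{-1}u_ju_j^*\Big)u_i\Big)\le2.
\]
Let $Y_0=Y1_{[0,9]}(|Y|)$. Then $\|(Y-Y_0)D^{1/2}\|_2\le\sqrt2/9<1/6$. By the Cauchy--Schwarz inequality, $|\tr((Y-Y_0)^*D^{1/2}YD^{1/2})|<1/6$.
\end{proof}

\subsection{Images of the test matrices in a semifinite algebra.}
Let $p<2$, and put
\[
Z=D^{1/2p}YD^{1/2p}=\sum_lm_l\otimes z_l,
\]
where $m_l=\rho^{1/2p}\gamma_l\rho^{1/2p}$ and $z_l=h^{1/2p}u_lh^{1/2p}$. By H\"older's inequality and Lemma \ref{test},
\begin{equation}\label{big}
\|Z\|_p\ge\|D^{1/2}YD^{1/2}\|_1\ge1/54.
\end{equation}
Let $E$ be the closed span of all the $z_l$ obtained for $t_0=2,3,\dots$. It is separable. Let $(\A,\tau)$ be semifinite, and let $a:E\to L^p(\A,\tau)$ satisfy $\|a\|_{cb}\le1$. We show that $W=(\Id\otimes a)Z$ tends to $0$ in norm as $t_0\to\infty$. By \eqref{big}, $a$ is then not a complete embedding, and this contradiction proves the theorem for $p<2$.

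As $a$ is contractive on rows, the set $a(E\cap h^sB_2)$ satisfies the hypothesis of Lemma \ref{dens}(1). So does the set of adjoints of $a(E\cap B_2h^s)$. Adding the two densities and using (P2), we get $d\ge0$ with $\tau(d)=2$ and
\[
a(E\cap h^sB_2)\subset d^sB_2,\qquad a(E\cap B_2h^s)\subset B_2d^s.
\]
Note that $d$ does not depend on $t_0$.

Since $s\le1/(2p)$, we can write $z_l=h^s\xi_l=\eta_lh^s$. Hence $a(z_l)=d^s\xi'_l=\eta'_ld^s$ with $\|\xi'_l\|_2\le\|\xi_l\|_2$ and $\|\eta'_l\|_2\le\|\eta_l\|_2$. By \eqref{gamma}, $m_l=\rho^s\zeta_l=t_l^{-2s}\zeta_l\rho^s$, where the $\zeta_l$ are orthogonal in $S^2$. Thus
\[
W=(\rho\otimes d)^s\,\Xi=\Xi'\,(\rho\otimes d)^s,
\]
with $\Xi=\sum\zeta_l\otimes\xi'_l$ and $\Xi'=\sum t_l^{-2s}\zeta_l\otimes\eta'_l$. Orthogonality and Lemma \ref{test} give
\[
\|\Xi\|_2\le\Big\|\sum\zeta_l\otimes\xi_l\Big\|_2=\|D^{1/2p-s}YD^{1/2p}\|_2\le1,
\]
and similarly $\|\Xi'\|_2\le1$.

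For $0<\delta<1$, let $f=1_{[\delta,1/\delta]}(d)$, which belongs to $\A$ because we work in the tracial spaces. Both $\|f^\perp W\|_p$ and $\|Wf^\perp\|_p$ are at most $\tau(df^\perp)^s$. Furthermore,
\[
fWf=\Big(\sum_lt_l^{-2s}\zeta_l\otimes d^sf\xi'_lfd^{-s}\Big)(\rho\otimes d)^s,
\]
and the first factor has $L^2$-norm at most $(t_0\delta)^{-2s}$. Hence
\[
\|W\|_p\le2\tau(df^\perp)^s+2^s(t_0\delta)^{-2s}.
\]
Let $t_0\to\infty$, and then $\delta\to0$. \qed

\section{Proof of Theorem \ref{THM2}, for $p>2$}\label{S7}

If the subspace is complemented, then $L^{p'}(\M)$ embeds into $L^{p'}(\N)$ by duality, and Section \ref{S6} applies. This proves case (2).

In case (3), the reduction of Section \ref{S6} allows us to assume that $\M$ is hyperfinite of type III, that $\A$ is semifinite, and that $a:L^p(\M)\to L^p(\A)$ satisfies $\|z\|\le\|(\Id\otimes a)z\|\le C\|z\|$ for all matrices $z$. We derive a contradiction. Put $q=p/2>1$.

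\subsection{Construction of a positive form.}
Let $(\M_r)$ be an increasing generating sequence of finite-dimensional subalgebras. Using Haar measures and a weak limit along a free ultrafilter, define
\[
\Gamma(z,z')=\lim_r\int_{U(\M_r)}a(uz)^*a(uz')\,du\in L^q(\A).
\]
This is a bounded sesquilinear map. It satisfies $\Gamma(xz,z')=\Gamma(z,x^*z')$ for $x\in\bigcup\M_r$, hence for all $x\in\M$ by Kaplansky's theorem and (P1). Extend it to matrices by $\Gamma(z,z')_{ij}=\sum_l\Gamma(z_{li},z'_{lj})$. The same identity then holds for matrices $x$ over $\M$. In particular, $\Gamma(z,z)=\Gamma(|z|,|z|)$.

By Mazur's lemma, $\Gamma(z,z)$ is a norm limit of convex combinations $\sum c_i|(\Id\otimes a)(u_iz)|^2$, with unitaries $u_i\in\M$. Such a combination equals $|(\Id\otimes a)w|^2$, where the column $w=(c_i^{1/2}u_iz)_i$ has norm $\|z\|_p$. So $\Gamma(z,z)\ge0$, and
\[
\kappa:=\inf\{\|\Gamma(z,z)\|_q:\ z\text{ a finite matrix},\ \|z\|_p=1\}\ge1.
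\]

Let $\eps>0$. By (P3), there are $r$ and a faithful density $h$ of $M_r\otimes\M$ with $\|\Gamma(h^{1/p},h^{1/p})\|_q\le\kappa+\eps$. Write $\Gamma(h^{1/p},h^{1/p})=d^{2/p}$, where $d$ is a positive element of the tracial space $L^1(M_r\otimes\A,\tau)$.

\subsection{Perturbation of an almost minimal element.}
Apply Lemma \ref{test} to the type III algebra $M_r\otimes\M$, the density $h$ and a number $t_0>1$. Let $\rho_i$ be the diagonal entries of $\rho$. Matrix entries below refer to the factor $M_2^{\otimes n}$. By \eqref{gamma}, $Y_{ij}=0$ unless $|\log(\rho_i/\rho_j)|\ge2\log t_0$.

Let $\chi$ be the trapezoidal function equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. It is the Fourier transform of a measure of norm at most $3$. So the Schur multiplier $1-\chi(\log(\rho_i/\rho_j)/\log t_0)$ has completely bounded norm at most $4$. It sends $Y_0$ to an element $Y_1$ with $\|Y_1\|\le36$ and the same pairing with $D^{1/2}YD^{1/2}$. Lemma \ref{test} then gives $\|D^{1/4}Y_1D^{1/4}\|_2\ge1/6$. Hence the real or the imaginary part of $Y_1/36$ is a self-adjoint contraction $H$ such that
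\[
\|D^{1/p}HD^{1/p}\|_q\ge\|D^{1/2}HD^{1/2}\|_1\ge\|D^{1/4}HD^{1/4}\|_2^2\ge432^{-2},
\]
and $H_{ij}=0$ unless $|\log(\rho_i/\rho_j)|\ge\log t_0$.

Put $z_\pm=(1\pm H)^{1/2}D^{1/p}$. Then $\|z_\pm\|_p^2=\|D^{2/p}\pm D^{1/p}HD^{1/p}\|_q$. By uniform convexity, one of these two numbers is at least $1+c$, where $c>0$ depends only on $p$. On the other hand,
\[
0\le\Gamma(z_\pm,z_\pm)=(\rho\otimes d)^{2/p}\pm W,\qquad W:=\Gamma(D^{1/p},HD^{1/p}).
\]
Therefore
\begin{equation}\label{final}
\kappa(1+c)\le\kappa+\eps+\|W\|_q.
\end{equation}

It remains to show that $\|W\|_q\to0$ as $t_0\to\infty$. Positivity for both signs gives $W=(\rho\otimes d)^{1/p}A(\rho\otimes d)^{1/p}$, for a self-adjoint contraction $A$ supported by the support of $\rho\otimes d$. If $H_{ij}=0$, then $W_{ij}=0$, and so $A_{ij}=0$. Let $f=1_{[\delta,1/\delta]}(d)$, which has finite trace, and let $F=\rho\otimes f$. Then
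\[
\|W\|_q\le2\big(\tau(d)\tau(df^\perp)\big)^{1/p}+\delta^{-2/p}\|F^{1/p}AF^{1/p}\|_q.
\]
Since $\sqrt{\rho_i\rho_j}\le t_0^{-1/2}(\rho_i+\rho_j)$ whenever $A_{ij}\ne0$,
\[
\|F^{1/4}AF^{1/4}\|_2^2=\sum_{i,j}\sqrt{\rho_i\rho_j}\,\|fA_{ij}f\|_2^2\le2\tau(f)\,t_0^{-1/2}.
\]
If $q\le2$, H\"older's inequality bounds $\|F^{1/p}AF^{1/p}\|_q$ by $\tau(f)^{1/q-1/2}\|F^{1/4}AF^{1/4}\|_2$. If $q>2$, Stein interpolation with $\|A\|\le1$ bounds it by $\|F^{1/4}AF^{1/4}\|_2^{2/q}$. Letting $t_0\to\infty$ and then $\delta\to0$, we get $\|W\|_q\to0$.

Now \eqref{final} gives $\kappa c\le\eps$ for every $\eps>0$, which contradicts $\kappa\ge1$. \qed

\begin{thebibliography}{99}
\bibitem{Ak} C. A. Akemann, \emph{The dual space of an operator algebra}, Trans. Amer. Math. Soc. 126 (1967).
\bibitem{Ar} J. Arazy, \emph{On large subspaces of the Schatten $p$-classes}, Compositio Math. 41 (1980).
\bibitem{AF} J. Arazy and Y. Friedman, \emph{Contractive projections in $C_p$}, Mem. Amer. Math. Soc. 95 (1992).
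\bibitem{Arh} C. Arhancet, \emph{Completely isometric subspaces of noncommutative $L^p$-spaces and contractive projections}, arXiv:2608.20082.
\bibitem{AR} C. Arhancet and Y. Raynaud, \emph{2-positive contractive projections on noncommutative $L^p$-spaces}, arXiv:1912.03128.
\bibitem{B} E. Boffy, \emph{Positive contractive projections in Schatten spaces}, arXiv preprint, September 2025.
\bibitem{CS} E. Christensen and A. M. Sinclair, \emph{Module mappings into von Neumann algebras and injectivity}, Proc. London Math. Soc. 71 (1995).
\bibitem{H} U. Haagerup, \emph{The Grothendieck inequality for bilinear forms on $C^*$-algebras}, Adv. Math. 56 (1985).
\bibitem{HM1} U. Haagerup and M. Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. 250 (2007).
\bibitem{HM2} U. Haagerup and M. Musat, \emph{Classification of hyperfinite factors up to completely bounded isomorphism of their preduals}, J. Reine Angew. Math. 630 (2009).
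\bibitem{HP} U. Haagerup and G. Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. 71 (1993).
\bibitem{HRS} U. Haagerup, H. P. Rosenthal and F. A. Sukochev, \emph{Banach embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math. Soc. 163 (2003).
\bibitem{J} M. Junge, \emph{Operator spaces and Araki--Woods factors: a quantum probabilistic approach}, Int. Math. Res. Pap. (2006).
\bibitem{JP} M. Junge and J. Parcet, \emph{Rosenthal's theorem for subspaces of noncommutative $L_p$}, Duke Math. J. 141 (2008).
\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative Burkholder/Rosenthal inequalities}, Ann. Probab. 31 (2003).
\bibitem{Ko} H. Kosaki, appendix to F. Hiai and Y. Nakamura, \emph{Distance between unitary orbits in von Neumann algebras}, Pacific J. Math. 138 (1989).
\bibitem{LP1} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$}, C. R. Acad. Sci. Paris 303 (1986).
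\bibitem{LP2} F. Lust-Piquard, \emph{A Grothendieck factorization theorem on 2-convex Schatten spaces}, Israel J. Math. 79 (1992).
\bibitem{Mau} B. Maurey, \emph{Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}, Ast\'erisque 11 (1974).
\bibitem{P1} G. Pisier, \emph{Projections from a von Neumann algebra onto a subalgebra}, Bull. Soc. Math. France 123 (1995).
\bibitem{P2} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque 247 (1998).
\bibitem{P3} G. Pisier, \emph{The operator Hilbert space $OH$ and type III von Neumann algebras}, Bull. London Math. Soc. 36 (2004).
\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.
\bibitem{Ran} N. Randrianantoanina, \emph{Kadec--Pe\l czy\'nski decomposition for Haagerup $L^p$-spaces}, Math. Proc. Cambridge Philos. Soc. 132 (2002).
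\bibitem{Ray} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory 48 (2002).
\bibitem{RX} Y. Raynaud and Q. Xu, \emph{On subspaces of non-commutative $L_p$-spaces}, J. Funct. Anal. 203 (2003).
\bibitem{T} M. Takesaki, \emph{Theory of Operator Algebras I--III}, Springer, 2002--2003.
\bibitem{X} Q. Xu, \emph{Embedding of $C_q$ and $R_q$ into noncommutative $L_p$-spaces, $1\le p<q\le2$}, Math. Ann. 335 (2006).
\end{thebibliography}

\end{document}
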